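\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vmargin=1in,hmargin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Zh}{\Z[\tfrac12]}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\ab}{\mathbf{ab}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oJ}{\overline{J}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
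\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{Torsion in the second homology group of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For large $g$, we calculate the second integral homology group of the Torelli group of a genus $g$ surface with one boundary component, up to a finite group of order $2^{O(g^2)}$. It has no odd torsion, and its $2$-torsion has rank $\frac83g^5-\frac23g^4+4g^3+O(g^2)$. Unlike the rational homology, it is not detected by the abelianization. We construct a new invariant using spin bordism and prove that it detects the missing classes, up to the same error.
\end{abstract}

\section{Introduction}

Kassabov--Putman \cite{KP} proved that the second homology group of the Torelli group is finitely generated as a module over the symplectic group. Their argument does not say what this group is. It is now known to be finitely generated, and its rank has been calculated. This paper is about its torsion.

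\p{Torelli group}
Write $\Mod_g^1$ for the mapping class group of a compact oriented surface $\Sigma_g^1$ of genus $g$ with one boundary component, and set $H_g=\HH_1(\Sigma_g^1)$. Homology has integer coefficients unless we say otherwise. The {\em Torelli group} $\I_g^1$ is the kernel of the surjection $\Mod_g^1\to\Sp(H_g)$. Johnson \cite{JohnsonAbel} showed for $g\geq3$ that
\begin{equation}\label{eqn:johnson}
\HH_1(\I_g^1)\cong\Z^r\oplus(\Z/2)^t,\qquad r=\binom{2g}{3},\quad t=\binom{2g}{2}+2g+1.
\end{equation}

\p{Second homology}
Minahan--Putman \cite{MP} calculated $\HH^2(\I_g^1;\Q)$ for $g\geq6$ and showed that it is spanned by cup products; see also \cite{PutmanCalc}. Gaifullin \cite{Gaifullin} proved that $\HH_k(\I_g^1)$ is finitely generated for $k\leq g-2$. Together with work of Kupers--Randal-Williams \cite{KRW}, this determines the rational cohomology in a stable range. Much less is known about torsion. Brendle--Farb \cite{BF} found on the order of $g^4$ independent mod $2$ classes in degree $2$ that are invisible rationally, and Vladimirov \cite{Vladimirov} studied the torsion classes coming from commuting separating twists. Our main theorem is as follows.

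\begin{maintheorem}\label{theorem:main}
For all sufficiently large $g$, the group $\HH_2(\I_g^1)$ has no odd torsion. Its torsion subgroup is isomorphic to $(\Z/2)^{s_g}\oplus E_g$, where $E_g$ is a $2$-group of order $2^{O(g^2)}$ and
\[s_g=\tfrac83g^5-\tfrac23g^4+4g^3+O(g^2).\]
\end{maintheorem}

\begin{remark}
Away from the prime $2$, Theorem \ref{theorem:main} and \cite{MP} give a complete calculation. At the prime $2$ we fall short of one, since we do not identify the error terms. Our proof also does not say how large $g$ must be.
\end{remark}

\p{The abelianization}
Theorem \ref{theorem:main} comes from a more precise description. Let $\gamma_k$ be the $k^{\text{th}}$ term of the lower central series of $\I_g^1$. The map from $\I_g^1$ to its abelianization gives an exact sequence
\begin{equation}\label{eqn:fiveterm}
0\longrightarrow N_g\longrightarrow\HH_2(\I_g^1)\longrightarrow\wedge^2\HH_1(\I_g^1)\longrightarrow\gamma_2/\gamma_3\longrightarrow0,
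\end{equation}
which defines $N_g$. The results of \cite{Gaifullin,MP} imply that $N_g$ is finite for $g\geq6$. One might expect it to vanish. It does not.

\begin{maintheorem}\label{theorem:theta}
For $g\geq9$ there is an $\Sp(H_g)$-equivariant homomorphism $\theta\colon N_g\to\wedge^3(H_g/2)$ whose image contains $x\wedge y\wedge z$ for all linearly independent and pairwise orthogonal $x,y,z\in H_g/2$. In particular, $N_g\neq0$.
\end{maintheorem}

The classes that $\theta$ detects are signed sums of $64$ abelian cycles. Our third theorem says that $\theta$ detects nearly all of $N_g$, and that nearly all of the torsion in $\wedge^2\HH_1(\I_g^1)$ comes from $\HH_2(\I_g^1)$.

\begin{maintheorem}\label{theorem:kernel}
For all sufficiently large $g$, the following hold.
\begin{enumerate}
\item[(i)] The group $N_g$ is a $2$-group.
\item[(ii)] The kernel of $\theta$ has order $2^{O(g^2)}$.
\item[(iii)] The image in $\gamma_2/\gamma_3$ of the torsion subgroup of $\wedge^2\HH_1(\I_g^1)$ has order $2^{O(g^2)}$.
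\end{enumerate}
\end{maintheorem}

The group $\gamma_2/\gamma_3$ has been studied by Faes--Massuyeau--Sato, and (iii) is related to their work, which we do not use.

\p{Method}
Kupers--Randal-Williams \cite{KRW} recover the rational cohomology of the Torelli group from the stable twisted cohomology of the mapping class group and the symplectic group. We follow their general plan, but semisimplicity fails over $\Z$ and has to be replaced.

We use the subgroups of $\Mod_g^1$ that fix a symplectic sublattice of $H_g$ pointwise. These are among Putman's partial Torelli groups \cite{PutmanPartial}. Their stable homology is described by a theorem of Galatius--Randal-Williams \cite{GRW}, and it determines certain coinvariants of $\HH_2(\I_g^1)$. The difficulty is to bound what is lost in passing to coinvariants. Some modular representation theory shows that $\HH_2(\I_g^1)$ depends polynomially on $H_g$. This makes the loss accessible to the functor homology of Djament \cite{Djament} and Djament--Vespa \cite{DV}. At the prime $2$ the loss is too large unless we also fix a spin structure, and it is the spin structure that reveals $\theta$.

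\p{Conventions}
The {\em rank} of an abelian group is the least $\rho$ such that each finitely generated subgroup has $\rho$ generators. It does not increase under passage to subgroups, quotients or sequential colimits, and it is subadditive in extensions. We write $\ab$ for the category of finitely generated free abelian groups and $T^n$ for the functor $A\mapsto A^{\otimes n}$. The standard symplectic basis of $H_g$ is $a_1,b_1,\ldots,a_g,b_g$, and we call $\langle a_i,b_i\rangle$ the $i^{\text{th}}$ {\em handle}.

\p{Outline}
We prove Theorem \ref{theorem:theta} in \S\ref{section:theta}. We then discuss polynomial modules in \S\ref{section:modules} and marked surfaces in \S\ref{section:marked}. These are used in \S\ref{section:polynomial} to show that $\HH_2(\I_g^1)$ is polynomial. Theorems \ref{theorem:kernel} and \ref{theorem:main} are proved in \S\ref{section:kernel}.

\section{Classes invisible to the abelianization}\label{section:theta}

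We recall Johnson's calculation in \S\ref{section:johnson} and construct $\theta$ in \S\ref{section:bordism}.

\subsection{The first homology group}\label{section:johnson}

Let $\SI$ be the category of unimodular symplectic lattices and isometric embeddings. Let $\SI^q$ be the analogous category of lattices $H$ equipped with a quadratic refinement $q\colon H\to\Z/2$ of the form. We give $H_g$ the refinement with $q(a_i)=q(b_i)=0$.

The groups $\HH_k(\I_g^1)$ form a functor $M_k$ on $\SI$, and hence on $\SI^q$; see \cite{MPW}. Mapping classes supported on disjoint subsurfaces commute, so there is a natural product
\begin{equation}\label{eqn:product}
M_1(H')\otimes M_1(H'')\longrightarrow M_2(H'\oplus H'').
\end{equation}
Its composition with $M_2\to\wedge^2M_1$ is the exterior product.

For $A\in\ab$, let $\mathcal B_3(A)$ be the space of polynomial functions $\Hom(A,\Z/2)\to\Z/2$ of degree at most $3$. Each $a\in A$ gives a linear function $\bar a$. Set
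\[J(A)=\wedge^3A\times_{\wedge^3(A/2)}\mathcal B_3(A).\]
This is a functor on $\ab$. A choice of $q$ identifies the set of all quadratic refinements on $H$ with $\Hom(H,\Z/2)$. Johnson's theorem \cite{JohnsonAbel} therefore says that on $\SI^q$ we have $M_1=J$ in genus at least $3$. The projection $\tau\colon M_1(H)\to\wedge^3H$ is the Johnson homomorphism.

\subsection{Spin bordism}\label{section:bordism}

\begin{proof}[Proof of Theorem \ref{theorem:theta}]
Write $\I=\I_g^1$ and $H=H_g$. Let $\Omega_*$ denote spin bordism and let $\eta\in\Omega_1$ be the generator. For a connected space $X$ there is a natural exact sequence
\[0\longrightarrow\HH_1(X)/2\stackrel{\eta}{\longrightarrow}\widetilde\Omega_2(X)\longrightarrow\HH_2(X)\longrightarrow0.\]
Indeed, the only relevant differential in the Atiyah--Hirzebruch spectral sequence is dual to $\mathrm{Sq}^2$ on $\HH^1$, which vanishes. Set $P=K(\HH_1(\I),1)$. Comparing the sequences for $B\I$ and $P$, we see that each $c\in N_g$ has a unique lift $\tilde c\in\widetilde\Omega_2(B\I)$ that maps to zero in $\widetilde\Omega_2(P)$. This lift is additive in $c$.

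Let $\mathbb T$ be the torus $K(H,1)$. A map from a closed spin manifold $S$ to $B\I$ gives a bundle $W\to S$ of closed genus $g$ surfaces containing a trivial disc bundle. The refinement $q$ gives a spin structure on $W$. There is also a map $W\to\mathbb T$ that is constant on the disc bundle and induces the identity on $\HH_1$ of each fiber. We get an $\Omega_*$-linear map
\[\AJ\colon\Omega_j(B\I)\longrightarrow\Omega_{j+2}(\mathbb T).\]
This refines the Abel--Jacobi construction of \cite{JohnsonSurvey,ChurchFarb}. In particular, for $x\in\widetilde\Omega_1(B\I)=\HH_1(\I)$ the image of $\AJ(x)$ in $\HH_3(\mathbb T)=\wedge^3H$ is $\tau(x)$.

The torus splits stably into spheres, so its Atiyah--Hirzebruch spectral sequence degenerates. A torsion element of $\Omega_4(\mathbb T)$ vanishes in $\HH_4(\mathbb T)$, and so it has a well-defined image in $\HH_3(\mathbb T;\Omega_1)=\wedge^3(H/2)$. Define $\theta(c)$ to be the image of the torsion element $\AJ(\tilde c)$.

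The value of $\theta(c)$ on $\xi_1\xi_2\xi_3\in\HH^3(\mathbb T)$ is the class of the spin $1$-manifold in $W$ dual to $\xi_1\xi_2\xi_3$. Changing $q$ by $\alpha\in\HH^1(\mathbb T;\Z/2)$ changes this value by $\langle\alpha\xi_1\xi_2\xi_3,[W]\rangle=0$. Thus $\theta$ is independent of $q$, and so it is natural with respect to $\SI$.

By equivariance, it remains to realize $a_1\wedge a_2\wedge a_3$. Let $x=(a_1\wedge a_2\wedge a_3,\bar a_1\bar a_2\bar a_3)\in J(H_3)$. For $\epsilon\in\{0,1\}^3$ define morphisms $\iota_\epsilon,\iota'_\epsilon\colon H_3\to H$ in $\SI^q$ by
\[\iota_\epsilon(a_i)=a_{i+3}+\epsilon_ia_i,\quad\iota_\epsilon(b_i)=b_{i+3},\qquad\iota'_\epsilon(a_i)=a_{i+6}+\epsilon_ia_i,\quad\iota'_\epsilon(b_i)=b_{i+6}.\]
The images of $\iota_\epsilon$ and $\iota'_{\epsilon'}$ are always orthogonal. By trilinearity, in $J(H)$ we have
\[\sum_\epsilon(-1)^{3-|\epsilon|}\iota_\epsilon(x)=x=\sum_\epsilon(-1)^{3-|\epsilon|}\iota'_\epsilon(x).\]
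Realize $\iota_\epsilon$ and $\iota'_{\epsilon'}$ by disjoint subsurfaces. The external product of reduced bordism classes then gives an element $\iota_\epsilon(x)\times\iota'_{\epsilon'}(x)$ of $\widetilde\Omega_2(B\I)$. Set
\[u=\sum_{\epsilon,\epsilon'}(-1)^{|\epsilon|+|\epsilon'|}\,\iota_\epsilon(x)\times\iota'_{\epsilon'}(x).\]

The image of $u$ in $\widetilde\Omega_2(P)$ is the Pontryagin square of $x$. This square equals $\eta x$. By naturality it is enough to check this for the circle, where it says that the Hopf construction on the multiplication of $S^1$ is the Hopf map. Therefore the image $c$ of $u$ in $\HH_2(\I)$ lies in $N_g$, and $\tilde c=u-\eta x$.

Finally, $\AJ(u)=0$. To see this, note that a fiberwise connected sum is bordant over $\mathbb T$ to a disjoint union. On a product of the Torelli groups of two disjoint subsurfaces, $\AJ$ is therefore a sum of maps each of which factors through one of the two projections. Both projections kill a product of reduced classes. We conclude that $\theta(c)$ is the image of $\eta\AJ(x)$, which is $\tau(x)=a_1\wedge a_2\wedge a_3$ modulo $2$.
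\end{proof}

\begin{lemma}\label{lemma:twice}
If $g\geq9$ and $c\in\HH_2(\I_g^1)$ is torsion, then $2c\in\ker\theta$.
\end{lemma}

\begin{proof}
By \eqref{eqn:johnson}, the space $P$ is a product of circles and copies of $\mathbb{RP}^\infty$. Its stable splitting shows that $\widetilde\Omega_2(P)$ is a sum of copies of $\Z$ and $\Z/2$. Any lift $u\in\widetilde\Omega_2(B\I)$ of $c$ is torsion, so $2u$ dies in $\widetilde\Omega_2(P)$. Hence $2c\in N_g$, and $\theta(2c)$ is twice the image of $\AJ(u)$ in $\wedge^3(H/2)$.
\end{proof}

\section{Polynomial modules}\label{section:modules}

Throughout this section, $\cS$ is either $\SI$ or $\SI^q$. An {\em $\cS$-module} is a functor from $\cS$ to abelian groups. We ignore the values of modules on lattices of small genus. For instance, $F=0$ means that $F(H_g)=0$ for large $g$.

\subsection{Preliminaries on polynomiality}

Inclusions of sets of handles turn an $\cS$-module into an FI-module. We call $F$ {\em polynomial} if this FI-module is finitely generated once its values in small genus are discarded. Polynomial modules are closed under submodules, quotients and extensions \cite{CEFN}. A polynomial functor on $\ab$ with finitely generated values restricts to a polynomial module.

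Let $\Delta F(K)$ be the cokernel of $F(K)\to F(H_1\oplus K)$. The functor $\Delta$ is exact on polynomial modules. The {\em degree} of a polynomial module $F$ is the least $d$ with $\Delta^{d+1}F=0$. Modules of degree $0$ are constant, so we can regard $\Delta^dF$ as a finitely generated abelian group. Nagpal's shift theorem \cite{Nagpal} gives the following.

\begin{lemma}\label{lemma:filtration}
Let $F$ be polynomial of degree $d$. If the genus of $K$ exceeds a bound independent of $m$, then filtering $F(H_m\oplus K)$ by the number of handles of $H_m$ that are used gives the successive quotients $(\Delta^sF)(K)^{\oplus\binom ms}$ for $s=0,\ldots,d$.
\end{lemma}

In particular, $F$ has degree at most $d$ if and only if $F(H_g)$ has rank $O(g^d)$. If a polynomial module has finite values, then their exponents are bounded.

We also need the following classification.

\begin{theorem}[Djament--Vespa \cite{DV}]\label{theorem:dv}
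Restriction from $\ab$ to $\SI^q$ induces an equivalence between the categories of polynomial functors of degree at most $d$ modulo those of degree less than $d$. Both are equivalent to the category of modules $V$ over the symmetric group $\mathfrak S_d$, with $V$ corresponding to $(V\otimes T^d)_{\mathfrak S_d}$.
\end{theorem}

In \cite{DV} there is no finiteness condition, and our polynomial modules give finitely generated $V$. Concretely, a polynomial $\SI^q$-module of degree $d$ and the corresponding functor $(V\otimes T^d)_{\mathfrak S_d}$ become isomorphic after passing to submodules and quotients that change them only by modules of lower degree.

Here are two consequences. First, $V\otimes T^n$ has no nonzero constant submodule for $n\geq1$, and $V\otimes T^1$ has no nonzero constant quotient. Hence
\begin{equation}\label{eqn:degreeone}
\text{a module of degree at most $1$ is an iterated extension of constants and some $V\otimes T^1$.}
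\end{equation}
Second, suppose that $2$ is inverted and that the automorphism $-1$ of each lattice acts trivially on $F$. Then $F$ does not have odd degree, since $-1$ acts on $T^d$ by $(-1)^d$. We refer to this as {\em parity}.

\subsection{Homology of modules}

Let $\HH_*(\cS;F)$ be the homology of the category $\cS$ with coefficients in $F$. Since $\cS$ has an initial object, constant modules have no higher homology.

Set $G=\bigcup_g\Aut_\cS(H_g)$ and $F(H_\infty)=\colim_gF(H_g)$. The group $G$ is the stable symplectic group or its theta subgroup. Let $BG^+$ be the plus construction on its perfect commutator subgroup, and let $Y$ be the homotopy fiber of $BG\to BG^+$.

\begin{lemma}\label{lemma:acyclic}
The natural map $\HH_*(Y;F(H_\infty))\to\HH_*(\cS;F)$ is an isomorphism for every $F$. These groups are finitely generated if $F$ is polynomial.
\end{lemma}

\begin{proof}
Both sides are homological functors that commute with direct sums, so we can assume that $F$ is represented by some lattice $H$. Then $F(H_\infty)=\Z[G/G_H]$, where $G_H$ is the stabilizer of an embedding of $H$. The left side is the homology of the fiber of $BG_H\to BG^+$. This fiber is acyclic, since homological stability shows that $BG_H^+\to BG^+$ is an equivalence. The first assertion follows.

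The isomorphism factors through $\HH_*(G;F(H_\infty))$. For polynomial $F$ this is finitely generated in each degree, by homological stability with polynomial coefficients \cite[\S5.4]{RWW} and the finiteness properties of arithmetic groups.
\end{proof}

In particular, $\HH_*(\cS;F)$ does not depend on the values of $F$ in small genus.

For $A\in\ab$, let $\mathrm{Bil}(A)=A^*\otimes A^*$, let $\sigma$ be its transposition, and let $Q(A)$ be the cokernel of $1+\sigma$. Thus $Q(A)$ is the group of alternating forms on $A$ equipped with a quadratic refinement.

\begin{theorem}[Djament \cite{Djament}]\label{theorem:djament}
For every polynomial functor $F$ on $\ab$ we have $\HH_*(\SI^q;F)\cong\Tor_*^{\ab}(\Z[Q],F)$.
\end{theorem}

We use it to make the following calculations.

\begin{lemma}\label{lemma:tensor}
Write $\HH_j(F)$ for $\HH_j(\SI^q;F)$.
\begin{enumerate}
\item[(a)] If $n$ is odd, then $\HH_j(T^n)=0$ for $j\leq2$.
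\item[(b)] If $n$ is even, then $\HH_0(T^n)$ is free abelian on the contractions along the perfect matchings of the $n$ factors, and $\HH_1(T^n)=\HH_2(T^n)=0$.
\item[(c)] For all $n$, we have $\HH_j(T^n)\otimes\Zh=0$ for $1\leq j\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum-diagonal adjunction identifies $\HH_*(T^n)$ with $\Tor$ over $\ab^n$ of $A_1\otimes\cdots\otimes A_n$ against
\[\Z[Q(A_1\oplus\cdots\oplus A_n)]=\bigotimes_i\Z[Q(A_i)]\otimes\bigotimes_{i<k}\Z[A_i^*\otimes A_k^*].\]
Split each factor as the sum of $\Z$ and its augmentation ideal $\overline\Z[-]$. We will use Pirashvili's lemma, which is another instance of the same adjunction. It says that $\Tor_*(-,T^1)$ vanishes on the diagonal of any bifunctor that is zero when either variable is zero. It also vanishes on constant functors.

The only summands that contribute are therefore those in which each $A_i$ occurs in exactly one augmentation ideal. They are indexed by the partial matchings of $\{1,\ldots,n\}$. Each contributes a derived tensor product with one factor for each matched pair and one for each unmatched point.

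Since $\Z[A_i^*\otimes A_k^*]$ is representable in $A_i$, the factor for a pair has homology $\Tor_*^\ab((T^1)^*,T^1)$. This is the Mac Lane homology of $\Z$. It is $\Z$ in degree $0$, is $\Z/i$ in degree $2i-1$, and is zero otherwise \cite{PW}.

The factor for an unmatched point has homology $\Theta_*=\Tor_*^\ab(\overline\Z[Q],T^1)$. The scalar $-1$ acts trivially on $Q$ and by $-1$ on $T^1$, so $2\Theta_*=0$. It remains to show that $\Theta_j=0$ for $j\leq2$. The complex
\[\mathrm{Bil}\stackrel{1-\sigma}{\longrightarrow}\mathrm{Bil}\stackrel{1+\sigma}{\longrightarrow}\mathrm{Bil}\]
has $\HH_0=Q$ and $\HH_1=0$. Apply $\overline\Z[-]$ to the associated simplicial abelian group. The result is a complex of functors with $\HH_0=\overline\Z[Q]$ and $\HH_1=0$. Its terms have the form $\overline\Z[\mathrm{Bil}^{\oplus k}]$, so $\Tor_*(-,T^1)$ vanishes on them by Pirashvili's lemma. The hyperhomology spectral sequence now gives $\Theta_0=\Theta_1=\Theta_2=0$.
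\end{proof}

\begin{lemma}\label{lemma:odd}
After tensoring with $\Zh$, the following hold.
\begin{enumerate}
\item[(a)] If $F$ is a polynomial $\SI^q$-module of degree at most $2$, then $\HH_j(\SI^q;F)=0$ for $1\leq j\leq3$.
\item[(b)] If $a,b\leq3$, then $\HH_1(\SI^q;\wedge^a\otimes\wedge^b)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The natural automorphism $-1$ acts trivially on the homology of $\SI^q$, so $V\otimes T^1$ has no homology. By \eqref{eqn:degreeone}, modules of degree at most $1$ have no higher homology.

If $F$ has degree $2$, then the functor $F'=(V\otimes T^2)_{\mathfrak S_2}$ of Theorem \ref{theorem:dv} is a summand of $V\otimes T^2$. By parity a submodule of $F'$ of lower degree is constant, and hence zero. So $F$ is an iterated extension of modules of degree at most $1$ and a submodule $F''\subset F'$ with $\deg(F'/F'')\leq1$. For $1\leq j\leq3$ the group $\HH_j(\SI^q;F'')$ injects into $\HH_j(\SI^q;F')$, which vanishes by Lemma \ref{lemma:tensor}. This proves (a).

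For (b), set $\mathfrak S=\mathfrak S_a\times\mathfrak S_b$, so that $\wedge^a\otimes\wedge^b$ is the module of coinvariants of $T^{a+b}\otimes\mathrm{sgn}$. By Lemma \ref{lemma:tensor} and the two hyperhomology spectral sequences, the group in question is a quotient of
\[\HH_1\big(\mathfrak S;\HH_0(\SI^q;T^{a+b})\otimes\mathrm{sgn}\big).\]
The coefficients form a signed permutation module on perfect matchings. The stabilizer of a matching is a $2$-group, except when $a=b=3$ and all three pairs join the two blocks. In that case the stabilizer is a diagonal $\mathfrak S_3$ acting with trivial sign, and $\HH_1(\mathfrak S_3;\Zh)=0$.
\end{proof}

\subsection{Derived coinvariants}

For $B\in\cS$, define
\[\Psi_jF(B)=\HH_j(\cS;F(B\oplus-)).\]
Short exact sequences of modules give long exact sequences of these groups.

\begin{lemma}\label{lemma:growth}
Let $F$ be polynomial of degree $d$.
\begin{enumerate}
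\item[(a)] The group $\Psi_0F(H_m)$ surjects onto $(\Delta^dF)^{\oplus\binom md}$.
\item[(b)] For $j\geq1$, the group $\Psi_jF(H_m)$ has rank $O(m^{d-1})$. It vanishes if $d=0$.
\item[(c)] If $\cS=\SI^q$ and $j\in\{1,2\}$, then $\Psi_jF(H_m)$ has rank $O(m^{d-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the filtration of Lemma \ref{lemma:filtration}. Each group $\HH_j(\cS;\Delta^sF)$ is finitely generated by Lemma \ref{lemma:acyclic}. The top quotient is constant, which gives (a) and (b). For (c), note that $\Delta^{d-1}F$ has degree $1$, so its $\HH_1$ and $\HH_2$ vanish by \eqref{eqn:degreeone} and Lemma \ref{lemma:tensor}(a).
\end{proof}

Call a linear map $\psi\colon B\to C$ to an object $C\in\cS$ {\em null} if the form on $C$, including its refinement when $\cS=\SI^q$, pulls back to zero. A null map gives embeddings
\[e_\psi\colon B\oplus K\longrightarrow B\oplus C\oplus K,\qquad e_\psi(b,k)=(b,\psi(b),k).\]
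Together with the functor $K\mapsto C\oplus K$, these induce an endomorphism $T_\psi$ of $\Psi_jF(B)$. We have $T_{(\psi,\psi')}=T_\psi T_{\psi'}$. We also have $T_0=1$, since $K\to C\oplus K$ is a natural transformation.

\begin{lemma}\label{lemma:invertible}
If $F$ is a polynomial $\SI^q$-module, then $T_\psi$ is invertible.
\end{lemma}

\begin{proof}
By Theorem \ref{theorem:dv}, the five lemma and induction on the degree, we can assume that $F$ is a functor on $\ab$, say of degree $d$. For $I\subset\{0,\ldots,d\}$, let $\psi_I\colon B\to C^{d+1}$ equal $\psi$ in the coordinates in $I$ and zero in the others. Then $\sum_I(-1)^{|I|}F(e_{\psi_I})=0$, so $(1-T_\psi)^{d+1}=0$.
\end{proof}

\section{Marked surfaces}\label{section:marked}

This section relates the groups $\Psi_jM_k$ to stable homotopy theory. Set $MT=MT\mathrm{SO}(2)$ if $\cS=\SI$ and $MT=MT\mathrm{Spin}(2)$ if $\cS=\SI^q$.

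For $A\in\ab$, an {\em $A$-marked lattice} is a pair $(H,f)$ with $H\in\cS$ and $f\colon H\to A$ linear. Define
\[\Phi F(A)=\colim_{(H,f)}F(H),\]
where the colimit is over marked lattices and embeddings that respect the markings. This is a functor on $\ab$. The markings $(H,\mathrm{id})$ give a map of $\cS$-modules $F\to\Phi F$.

\begin{proposition}\label{proposition:marked}
Let $B=H_m$. There are null maps $\psi_1,\psi_2,\ldots$ out of $B$ and a connected loop space $Z$ with the following properties. Let $\widehat\Psi_jF$ be the colimit of $\Psi_jF(B)$ along $T_{\psi_1},T_{\psi_2},\ldots$.
\begin{enumerate}
\item[(a)] For every $F$ we have $\widehat\Psi_0F\cong\Phi F(B)$.
\item[(b)] There is an exact sequence $\widehat\Psi_2M_1\to\widehat\Psi_0M_2\to\HH_2(Z)$. The second map is induced by maps from the classifying spaces of the Torelli groups to $Z$.
\item[(c)] There is a fibration sequence $Z\to\Omega_0^\infty(MT\wedge K(B,1)_+)\to BG^+$.
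\end{enumerate}
\end{proposition}

\begin{proof}
Consider the monoid $\mathcal M$ of moduli spaces of connected oriented (respectively spin) surfaces with one boundary component and a map to $K(B,1)$ that is constant on the boundary. Its components correspond to the isomorphism classes of $B$-marked lattices $(H,f)$. The component of $(H,f)$ is the classifying space of the preimage of $\Aut(H,f)$ in the mapping class group. Galatius--Randal-Williams \cite[Theorems A and B]{GRW} proved that $\mathcal M$ is homotopy commutative and that
\[\Omega B\mathcal M\simeq\Omega^\infty(MT\wedge K(B,1)_+).\]
Their theorem does not require the target of the maps to be simply connected.

Call $(C,f)$ {\em null} if the adjoint map $B^*\to C^*\cong C$ is null. Every marked lattice is a summand of a null one: add a copy with the form negated. We can therefore compute the group completion of $\mathcal M$ by starting with $(B,\mathrm{id})$ and adding null marked lattices $(C_i,f_i)$, with each isomorphism class occurring infinitely often. By homotopy commutativity, we may first add infinitely many handles with the zero marking.

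After $i$ steps we have a marked lattice $(H^i,f^i)$ of infinite genus. Since the $(C_i,f_i)$ are null, the adjoint of $f^i$ embeds $B^*$ isometrically. Thus $H^i\cong B\oplus K^i$, with $f^i$ the projection to $B$, and $\Aut(H^i,f^i)=\Aut(K^i)$ is a copy $G^i$ of $G$. In these coordinates, $H^{i-1}\to H^i$ is a map $e_{\psi_i}$ with $\psi_i$ null.

It follows that $\widehat\Psi_0F=\colim_iF(H^i)_{G^i}$. Every marked lattice $(H,f)$ embeds in some $(H^i,f^i)$. Any two embeddings become conjugate in $(H^i,f^i)\oplus(H,f)$, since each of them is carried to the inclusion of the last summand by a swap. This sum embeds in a later term, so (a) follows.

Let $\Gamma^i$ be the preimage of $G^i$ in the stable mapping class group, and set $\Gamma=\bigcup\Gamma^i$ and $G^\infty=\bigcup G^i$. The group completion theorem with local coefficients \cite{RW} gives an acyclic map $B\Gamma\to\Omega_0^\infty(MT\wedge K(B,1)_+)$. Sending a surface to its first homology is a map of monoids, so it induces a loop map from this space to $BG^+$. Let $Z$ be its homotopy fiber. It is connected because $\Gamma\to G^\infty$ is surjective and $(BG^\infty)^+\simeq BG^+$ by homological stability. This gives (c).

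The homotopy fiber $X$ of $B\Gamma\to BG^+$ maps acyclically to $Z$. It also fibers over the homotopy fiber of $BG^\infty\to BG^+$, with fiber the classifying space of the stable Torelli group. By Lemma \ref{lemma:acyclic}, the resulting spectral sequence is
\[E^2_{jk}=\widehat\Psi_jM_k\Longrightarrow\HH_{j+k}(Z).\]
Since $M_0$ is constant, $E^2_{j0}=0$ for $j>0$. This gives (b).
\end{proof}

The stable splitting of the torus gives
\begin{equation}\label{eqn:splitting}
\pi_j(MT\wedge K(B,1)_+)\cong\bigoplus_i\wedge^iB\otimes\pi_{j-i}MT.
\end{equation}
We will also use Hopf's exact sequence
\begin{equation}\label{eqn:hopf}
\pi_2Z\longrightarrow\HH_2(Z)\longrightarrow\wedge^2\pi_1Z\longrightarrow0.
\end{equation}
As $Z$ is a loop space, the kernel of its first map is torsion.

\begin{lemma}\label{lemma:pitwo}
If $\cS=\SI^q$, then the torsion subgroup of $\pi_2Z$ is a $2$-group of order at most $2^{\binom{2m}3+O(m^2)}$.
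\end{lemma}

\begin{proof}
The homotopy groups of $MT$ are finitely generated and vanish below degree $-2$, with $\pi_{-2}MT=\Z$ and $\pi_{-1}MT=\Z/2$. Also $\pi_3BG^+=\Z/24$ by \cite{KK}. Proposition \ref{proposition:marked}(c) and \eqref{eqn:splitting} give the bound on the order.

After inverting $2$, the spectrum $MT$ agrees with $MT\mathrm{SO}(2)$, whose homotopy groups in degrees $-2,\ldots,2$ are $\Z,0,\Z,0,\Z$. To exclude odd torsion, it is thus enough to show that $\pi_3MT\mathrm{SO}(2)\to\pi_3B\Sp^+$ is nonzero at the prime $3$. At this prime we may replace $\pi_3$ by $\HH_3$, and by Harer stability we may use closed surfaces.

Let $\Z/3$ act on a sphere with $3n$ handles by a rotation that permutes the handles freely, where $n$ is large and prime to $3$. Its action on complex homology is $2n$ copies of the regular representation, which has nonzero second Chern class. The second Chern class of the flat bundle over $B\Sp$ is torsion, so $\HH_3(\Z/3)\to\HH_3(\Sp)$ is nonzero.
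\end{proof}

\section{From finite generation to polynomiality}\label{section:polynomial}

In this section $\cS=\SI$. Our goal is the following.

\begin{proposition}\label{proposition:polynomial}
The module $M_2$ is polynomial.
\end{proposition}

Call $F$ {\em finitely generated} if for some $e$ the group $F(H_e)$ is finitely generated and its images span $F(H_g)$ for all $g\geq e$. We use two known results.
\begin{itemize}
\item Gaifullin \cite{Gaifullin} proved for $g\geq4$ that $M_2(H_g)$ is a finitely generated abelian group on which every transvection acts unipotently.
\item Miller--Patzt--Wilson \cite{MPW} proved over $\Z$ that $M_2$ is generated in bounded genus, and that the central stability homology of a polynomial module vanishes in large genus in each degree. By the long exact sequence, if $F\subset M_2$ is finitely generated and $F/F'$ is polynomial, then $F'$ is finitely generated.
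\end{itemize}
Unipotence alone does not rule out exponential growth. For example, transvections act unipotently on $\F_2[H_g/2]$.

\subsection{Detecting nonzero modules}

Let $p$ be a prime and $V=H_g/p$. By a theorem of Steinberg \cite{Steinberg}, the simple $\F_p[\Sp(V)]$-modules are the modules $L$ with highest weight $\sum_in_i\omega_i$, where the $\omega_i$ are the fundamental weights and $0\leq n_i<p$. A basis $\mathbf x=(x_1,\ldots,x_g)$ of a Lagrangian determines a highest weight vector $\ell_{\mathbf x}\in L^*$. These vectors are permuted by $\Sp(V)$ and span $L^*$. For $z\in L$, the value $\ell_{\mathbf x}(z)$ is a linear function of the tensor
\begin{equation}\label{eqn:tensor}
\bigotimes_i(x_1\wedge\cdots\wedge x_i)^{\otimes n_i}.
\end{equation}

\begin{lemma}\label{lemma:rows}
For all $e$ and $p$ there is some $\rho$, independent of $g$, with the following property. If $L$ contains a nonzero vector $z$ fixed by $\Sp(W^\perp)$, where $W=H_e/p$, then $n_i=0$ for $i>\rho$.
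\end{lemma}

\begin{proof}
Choose $\mathbf x$ with $\ell_{\mathbf x}(z)\neq0$, and let $X$ be its span. Adding earlier vectors to later ones does not change \eqref{eqn:tensor}. In this way we can arrange that at most $2e$ of the $x_i$ form a basis of $X\cap W$, and then that all but at most $2e$ of the remaining ones lie in $W^\perp$. Call the indices of these last vectors {\em free}. At most $4e$ indices are not free.

The $x_j$ with $j$ free are independent modulo the span of $W$ and the other $x_i$. Given a set $I$ of free indices, we can therefore extend $(x_j)_{j\in I}$ to a symplectic basis $(x_j,y_j)_{j\in I}$ of a subspace $C_I$ orthogonal to $W$ and to every $x_i$ with $i\notin I$. The value $\ell_{\mathbf x}(z)$ is unchanged when $\Sp(C_I)$ acts on $\mathbf x$.

We will twice use the following fact. A polynomial on $\F_p^b$ of degree less than $b(p-1)$ has values summing to zero. It therefore cannot vanish at the origin and equal a fixed nonzero constant everywhere else.

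Suppose that $i$ and $i+1$ are free and $n_i\neq0$. Let $\mathrm{SL}_2(\F_p)$ act on $\langle x_i,x_{i+1}\rangle$. Then $\ell_{\mathbf x}(z)$ is a homogeneous polynomial of degree $n_i\leq p-1$ in $x_i\in\F_p^2\setminus0$, and it is a nonzero constant. This is impossible. So at most $8e+1$ of the $n_i$ are nonzero, and $\sum n_i\leq D$ for $D=(8e+1)(p-1)$.

Next, suppose that $I$ is an interval of $2D+1$ free indices on which $n_i=0$, and that $n_k\neq0$ for some $k$ beyond $I$. The vectors indexed by $I$ enter \eqref{eqn:tensor} only through $w=\bigwedge_{j\in I}x_j$, and they do so homogeneously of degree between $1$ and $D$. For nonzero $v\in\langle y_j\mid j\in I\rangle$, let $\iota_v$ denote contraction with $v$. Then $(\iota_vw)\wedge v$ is a nonzero Pl\"ucker vector of a Lagrangian in $C_I$, so it lies in the $\Sp(C_I)$-orbit of $w$. Substituting it for $w$ gives a homogeneous polynomial in $v\in\F_p^{2D+1}$ of positive degree at most $2D$ that is a nonzero constant away from the origin. This is also impossible.

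At most $12e+1$ indices fail to be free or have $n_i\neq0$, so we can take $\rho=(12e+2)(2D+1)$.
\end{proof}

\begin{lemma}\label{lemma:detect}
If $F\subset M_2$ is finitely generated and $\Phi F=0$, then $F=0$.
\end{lemma}

\begin{proof}
Suppose that $F\neq0$ is generated in genus $e$. There is a prime $p$ such that $F(H_g)/p\neq0$ for infinitely many $g$. Indeed, if some $F(H_g)$ with $g\geq e$ is finite then its order kills all later values, and otherwise any prime will do.

For these $g$, choose a simple quotient $L_g$ of $F(H_g)/p$. Transvections act on it with $p$-power order. By the solution of the congruence subgroup problem \cite{BMS}, the action factors through some $\Sp_{2g}(\Z/p^k)$. Since $L_g$ is simple, it then factors through $\Sp_{2g}(\F_p)$. Some element $z_g$ of a fixed finite generating set of $F(H_e)$ has nonzero image in $L_g$. By Lemma \ref{lemma:rows}, the functionals $\ell_{\mathbf x}$ on $L_g$ depend only on $x_1,\ldots,x_\rho$, and they are polynomials in these vectors of degree bounded independently of $g$.

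Fix $H\in\SI$ and $\mathbf u\in(H/p)^\rho$, and embed $H$ in $H_g$. Call an isotropic tuple $\mathbf x=(x_1,\ldots,x_\rho)$ {\em generic over $\mathbf u$} if it projects to $\mathbf u$ in $H/p$ and to an independent tuple in $H^\perp/p$. For large $g$ such tuples exist, and by Witt's theorem they form one $\Sp(H^\perp)$-orbit. For $z\in F(H)$, the value
\[\phi_g(z,\mathbf u)=\ell_{\mathbf x}(z)\in\F_p\]
is therefore independent of the generic tuple $\mathbf x$ and of the embedding. If $H\subset H'$ and $\mathbf u'$ projects to $\mathbf u$, then a tuple that is generic over $\mathbf u'$ is generic over $\mathbf u$. So $\phi_g(z,\mathbf u')=\phi_g(z,\mathbf u)$.

We claim that for large $g$ there is some $\mathbf u\in(H_e/p)^\rho$ with $\phi_g(z_g,\mathbf u)\neq0$. Choose any $\mathbf x$ with $\ell_{\mathbf x}(z_g)\neq0$. Let $R$ be an isotropic subspace that is orthogonal to the span of $H_e/p$ and the $x_i$ and meets this span trivially. We can take $\dim R\to\infty$ as $g\to\infty$. The function $\mathbf y\mapsto\ell_{\mathbf x+\mathbf y}(z_g)$ on $R^\rho$ is nonzero and has bounded degree, so it is nonzero on a proportion of $R^\rho$ that is bounded below. The proportion of independent tuples tends to $1$. For independent $\mathbf y$ the tuple $\mathbf x+\mathbf y$ is generic, and the claim follows.

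Pass to an infinite set of $g$ on which $z_g$ and $\mathbf u$ are constant, and let $\phi$ be the limit of the $\phi_g$ along a nonprincipal ultrafilter on this set. A marking $H\to\Z^\rho$ determines an element of $(H/p)^\rho$ by duality, so $\phi$ is a nonzero homomorphism $\Phi F(\Z^\rho)\to\F_p$.
\end{proof}

\subsection{Descending on the degree}

\begin{proof}[Proof of Proposition \ref{proposition:polynomial}]
We prove the following by induction on $d$.
\begin{itemize}
\item[($\dagger$)] If $F\subset M_2$ is finitely generated and $\Phi F(H_m)$ has rank $O(m^d)$, then $F$ is polynomial.
\end{itemize}
This is enough. By Proposition \ref{proposition:marked}, Lemma \ref{lemma:growth}, \eqref{eqn:splitting} and \eqref{eqn:hopf}, the rank of $\Phi M_2(H_m)$ is $O(m^6)$.

So let $F$ be as in ($\dagger$). The cross-effect decomposition shows that $\Phi F$ is a polynomial functor on $\ab$ of degree at most $d$. It is a quotient of $F(H_e)\otimes\Z[\Hom(H_e,-)]$ for some $e$. Being polynomial, it is killed by a power of the augmentation ideal, so its values are finitely generated.

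Let $F'$ be the kernel of $F\to\Phi F$. Then $F/F'$ is polynomial of degree at most $d$, and so $F'$ is finitely generated. The map $\Phi F'\to\Phi F$ is zero, because $\Phi F'$ is generated as a functor on $\ab$ by the image of $F'$. By Proposition \ref{proposition:marked}(a), the group $\Phi F'(H_m)$ is therefore a quotient of $\widehat\Psi_1(F/F')$. Now apply Lemma \ref{lemma:growth}(b). If $d=0$, then $\Phi F'=0$, so $F'=0$ by Lemma \ref{lemma:detect}. If $d>0$, then $\Phi F'(H_m)$ has rank $O(m^{d-1})$, so $F'$ is polynomial by induction. In both cases $F$ is polynomial.
\end{proof}

\section{The kernel of the map to the abelianization}\label{section:kernel}

From now on $\cS=\SI^q$ and $B=H_m$ with $m\geq3$. We write $\Psi_jF$ for $\Psi_jF(B)$, and we call a group depending on $m$ {\em small} if it has rank $O(m^2)$.

Write \eqref{eqn:fiveterm} as two short exact sequences of modules
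\[0\to N\to M_2\to\oM\to0\qquad\text{and}\qquad0\to\oM\to\wedge^2J\to L\to0.\]
By Proposition \ref{proposition:polynomial}, all of these modules are polynomial. Lemma \ref{lemma:invertible} thus lets us replace $\widehat\Psi_j$ by $\Psi_j$ in Proposition \ref{proposition:marked}. By Lemma \ref{lemma:growth}(a), a polynomial module with small $\Psi_0$ has degree at most $2$.

\subsection{Products}

Write $J(B\oplus K)=J(B)\oplus\oJ(K)$, where $\oJ(K)$ is the kernel of the map induced by the projection to $B$. Then $\wedge^2J(B\oplus K)=U(K)\oplus V(K)$, with
\[U(K)=\wedge^2J(B)\oplus\big(J(B)\otimes\oJ(K)\big)\qquad\text{and}\qquad V(K)=\wedge^2\oJ(K).\]
We will show that $V$ has little homology and that the homology of $U$ comes from products.

\begin{lemma}\label{lemma:V}
The group $\HH_1(\cS;V)$ is small. The group $\HH_0(\cS;V)$ is the sum of a small group and a free abelian group of rank $2m^4+O(m^3)$.
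\end{lemma}

\begin{proof}
Decompose $\oJ(K)$ according to which basis vectors of $B$ occur. Each of the $n=\binom{2m}2$ pairs of basis vectors contributes a copy of $K$. Each single basis vector $a$ contributes the span of the elements $(a\wedge x\wedge y,\bar a\bar x\bar y)$ with $x,y\in K$. This span is a copy of
\[\Lambda(K)=(K\otimes K)/\langle x\otimes y+y\otimes x\rangle,\]
since both are extensions of $\wedge^2K$ by $K/2$. The empty set contributes one further functor, which does not depend on $m$.

So $V$ is the sum of $\binom n2$ copies of $T^2$, of $2mn$ copies of $T^1\otimes\Lambda$, and of $O(m^2)$ functors from a fixed finite list. We have $\HH_0(\cS;T^2)=\Z$ and $\HH_1(\cS;T^2)=0$ by Lemma \ref{lemma:tensor}. There is an exact sequence $T^3\to T^3\to T^1\otimes\Lambda\to0$, so the same lemma shows that $\HH_0$ and $\HH_1$ of $T^1\otimes\Lambda$ vanish.
\end{proof}

Let $D\subset M_2$ be the submodule spanned by the products \eqref{eqn:product}.

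\begin{lemma}\label{lemma:U}
For $j\in\{0,1\}$, the composition $\Psi_jD\to\Psi_j(\wedge^2J)\to\HH_j(\cS;U)$ is surjective. For $j=0$, every torsion element of the target lifts to a torsion element.
\end{lemma}

\begin{proof}
Let $C$ be the hyperbolic form on $B\oplus B^*$. Its two Lagrangians give null maps $\psi,\psi'\colon B\to C$ with $\langle\psi(b),\psi'(b')\rangle=-\langle b,b'\rangle$. The embeddings
\[e_\psi\colon B\to B\oplus C\oplus K\qquad\text{and}\qquad e_{\psi'}\colon B\oplus K\to B\oplus C\oplus K\]
then have orthogonal images. The product \eqref{eqn:product} gives a map
\[\mu\colon J(B)\otimes J(B\oplus K)\longrightarrow D(B\oplus C\oplus K)\]
that is natural in $K$, and $\mu(x\otimes y)$ maps to $e_\psi(x)\wedge e_{\psi'}(y)$ in $\wedge^2J$.

Both embeddings commute with the projections to $B$. If $y\in\oJ(K)$, the $U$-component of $e_\psi(x)\wedge e_{\psi'}(y)$ is therefore $(0,x\otimes e_{\psi'}(y))$. If $y\in J(B)$, its $\wedge^2J(B)$-component is $x\wedge y$. So the map induced by $\mu$ from
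\[\HH_j\big(\cS;J(B)\otimes J(B)\big)\oplus\HH_j\big(\cS;J(B)\otimes\oJ\big)\]
to $\HH_j(\cS;U)$ is triangular. One diagonal entry is induced by $J(B)\otimes J(B)\to\wedge^2J(B)$, which is a split surjection of abelian groups. The other is the restriction of $T_{\psi'}$ to the kernel of the projection to $B$. It is invertible by Lemma \ref{lemma:invertible}, applied to the functor $J(B)\otimes J(-)$. Both assertions follow.
\end{proof}

The next lemma shows where $\Psi_0N$ can come from.

\begin{lemma}\label{lemma:pieces}
The group $\Psi_0N$ has a filtration whose successive quotients are the cokernel of $\Psi_1M_2\to\Psi_1\oM$, a subquotient of $\Psi_2J$, and a subquotient of the torsion subgroup of $\pi_2Z$.
\end{lemma}

\begin{proof}
Consider the maps $\Psi_0N\to\Psi_0M_2\to\HH_2(Z)$. The kernel of the first is the indicated cokernel. The kernel of the second is a quotient of $\Psi_2J$ by Proposition \ref{proposition:marked}(b). A map from the Torelli group to the abelian group $\pi_1Z$ factors through the abelianization, so $\Psi_0N$ maps to zero in $\wedge^2\pi_1Z$. By \eqref{eqn:hopf}, its image in $\HH_2(Z)$ comes from $\pi_2Z$. This image is torsion because $N$ is, and the kernel of the Hurewicz map is torsion. So it comes from the torsion subgroup of $\pi_2Z$.
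\end{proof}

\subsection{Odd primes}

\begin{proof}[Proof of Theorem \ref{theorem:kernel}(i)]
Tensor everything with $\Zh$, so that $J=\wedge^3$. By Lemma \ref{lemma:growth}(a) it is enough to show that $\Psi_0N=0$. We use Lemma \ref{lemma:pieces}.

The torsion subgroup of $\pi_2Z$ vanishes by Lemma \ref{lemma:pitwo}. The module $\wedge^3(B\oplus K)$ is a sum of copies of $\wedge^iK$ with $i\leq3$. Those with $i$ odd have no homology because of the action of $-1$, and Lemma \ref{lemma:odd}(a) applies to the others. So $\Psi_2J=0$. It remains to prove that $\Psi_1\oM=0$, which is the last of the three claims below.

Let $\kappa\colon\wedge^2(\wedge^3)\to\mathrm{Sym}^2(\wedge^2)$ be the contraction
\[\kappa\big((x_1\wedge x_2\wedge x_3)\wedge(y_1\wedge y_2\wedge y_3)\big)=\sum_{i,k\in\Z/3}\langle x_i,y_k\rangle\,(x_{i+1}\wedge x_{i+2})(y_{k+1}\wedge y_{k+2}).\]
Let $R$ be its kernel. The image $\overline D$ of $D$ in $\wedge^2(\wedge^3)$ lies in $R\cap\oM$.

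\begin{claim}\label{claim:contraction}
The cokernel of $\kappa$ and the module $R/\overline D$ have degree at most $2$.
\end{claim}

If $y,y'\in\wedge^2$ are monomials in four different handles and $\langle a,b\rangle$ is a fifth handle, then $\kappa((y\wedge a)\wedge(y'\wedge b))=yy'$. So the cokernel of $\kappa$ has degree at most $3$.

By Lemma \ref{lemma:U}, the group $\Psi_0(\wedge^2(\wedge^3)/\overline D)$ is a quotient of $\HH_0(\cS;V)$. By Lemma \ref{lemma:V}, it has rank at most $48\binom m4+O(m^3)$. Hence $\wedge^2(\wedge^3)/\overline D$ has degree at most $4$, and its $\Delta^4$ has $48$ generators. The map $\kappa$ takes this onto $\Delta^4\mathrm{Sym}^2(\wedge^2)$, which is free of rank $48$. So $\kappa$ is an isomorphism on $\Delta^4$, and $R/\overline D$ has degree at most $3$. Parity completes the proof.

\begin{claim}\label{claim:R}
We have $\Psi_1(R\cap\oM)=0$.
\end{claim}

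The functor $\mathrm{Sym}^2(\wedge^2)$ is a summand of $T^4$, so its $\Psi_2$ vanishes by Lemma \ref{lemma:tensor}(c). By Claim \ref{claim:contraction} and Lemma \ref{lemma:odd}(a), we get $\Psi_2(\operatorname{im}\kappa)=0$. Next, $\wedge^2(\wedge^3)$ is a summand of $\wedge^3\otimes\wedge^3$, so its $\Psi_1$ vanishes by Lemma \ref{lemma:odd}(b). These two facts give $\Psi_1R=0$. Finally, $R/(R\cap\oM)$ has degree at most $2$, so its $\Psi_2$ vanishes and the claim follows.

\begin{claim}
We have $\Psi_1\oM=0$.
\end{claim}

By Claim \ref{claim:R}, it is enough to prove this for $I=\kappa(\oM)$. Embed $\wedge^4$ in $\mathrm{Sym}^2(\wedge^2)$ by
\[w\wedge x\wedge y\wedge z\longmapsto(w\wedge x)(y\wedge z)-(w\wedge y)(x\wedge z)+(w\wedge z)(x\wedge y).\]
The quotient is torsion-free. Rationally and up to a nonzero scalar, the composition of $\kappa$ with the map to this quotient is the commutator map $\wedge^2J\to\gamma_2/\gamma_3$ followed by the second Johnson homomorphism \cite{Morita}. It therefore kills $\oM$, and so $I\subset\wedge^4$.

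By Theorem \ref{theorem:dv}, there is an integer $k$ such that $I$ and $k\cdot\wedge^4$ agree modulo modules of degree at most $3$. By parity, they agree modulo modules of degree at most $2$. Since $\wedge^4$ is a summand of $\wedge^3\otimes\wedge^1$, Lemma \ref{lemma:odd}(b) gives $\Psi_1(k\cdot\wedge^4)=0$. Two applications of Lemma \ref{lemma:odd}(a) now show that $\Psi_1$ vanishes on $I\cap(k\cdot\wedge^4)$ and then on $I$.
\end{proof}

\subsection{The prime $2$}

We return to integer coefficients.

\begin{proof}[Proof of Theorem \ref{theorem:kernel}(ii) and (iii)]
By Lemma \ref{lemma:U}, the group $\Psi_0L$ is a quotient of $\HH_0(\cS;V)$. Lemmas \ref{lemma:V} and \ref{lemma:growth}(a) then show that $L$ has degree at most $4$.

\begin{claim}\label{claim:small}
The cokernel of $\Psi_1M_2\to\Psi_1\oM$ is small.
\end{claim}

The kernel of $\Psi_1\oM\to\Psi_1(\wedge^2J)$ is a quotient of $\Psi_2L$, which is small by Lemma \ref{lemma:growth}(c). The cokernel of $\Psi_1M_2\to\Psi_1(\wedge^2J)$ is a quotient of $\HH_1(\cS;V)$ by Lemma \ref{lemma:U}, so it is small by Lemma \ref{lemma:V}. The claim follows.

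\begin{claim}
The kernel of $\theta$ has degree at most $2$.
\end{claim}

The module $N$ is polynomial and its values are finite $2$-groups, so it is killed by a fixed power of $2$. A small subquotient of $\Psi_0N$ thus has order $2^{O(m^2)}$. The group $\Psi_2J$ is small by Lemma \ref{lemma:growth}(c). Combining Lemma \ref{lemma:pieces}, Claim \ref{claim:small} and Lemma \ref{lemma:pitwo}, we get
\[\log_2|\Psi_0N|\leq\binom{2m}3+O(m^2)=8\binom m3+O(m^2).\]
By Lemma \ref{lemma:growth}(a), the module $N$ has degree at most $3$ and $|\Delta^3N|\leq2^8$.

By Theorem \ref{theorem:theta}, the image of $\theta$ contains every basis monomial involving three different handles. So $\Delta^3\theta$ maps onto $\Delta^3(\wedge^3/2)=(\Z/2)^8$. It must be an isomorphism, which proves the claim. Since $N$ has bounded exponent, (ii) follows.

\begin{claim}
The image $L'\subset L$ of the torsion submodule of $\wedge^2J$ has degree at most $2$.
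\end{claim}

The kernel of $\Psi_0L'\to\Psi_0L$ is a quotient of $\Psi_1(L/L')$, which is small by Lemma \ref{lemma:growth}(c). Each element of its image comes from a torsion element of $\Psi_0(\wedge^2J)$. By Lemma \ref{lemma:U}, we can change this torsion element by an element of $\Psi_0D$ so that it lies in the torsion subgroup of $\HH_0(\cS;V)$. That subgroup is small by Lemma \ref{lemma:V}. So $\Psi_0L'$ is small, which proves the claim. Since $L'$ is killed by $2$, (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $A_g$ be the torsion subgroup of $\HH_2(\I_g^1)$, and let $r$ and $t$ be as in \eqref{eqn:johnson}. The torsion subgroup of $\wedge^2\HH_1(\I_g^1)$ is $(\Z/2)^{rt+\binom t2}$. Since $N_g$ is finite, $A_g$ is an extension by $N_g$ of the kernel of the map from this torsion subgroup to $\gamma_2/\gamma_3$. By Theorem \ref{theorem:kernel}(i), it is a $2$-group.

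The cokernel of $\theta$ is spanned by the $O(g^2)$ monomials that involve only two handles. Parts (ii) and (iii) of Theorem \ref{theorem:kernel} therefore give
\[\log_2|A_g|=rt+\binom t2+r+O(g^2)=\tfrac83g^5-\tfrac23g^4+4g^3+O(g^2).\]
Write $A_g=(\Z/2)^{s_g}\oplus E_g$, where $E_g$ has no summand of order $2$. Lemma \ref{lemma:twice} shows that $|E_g|\leq|2A_g|^2\leq|\ker\theta|^2=2^{O(g^2)}$. The theorem follows.
\end{proof}

\begin{thebibliography}{99}\footnotesize

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\geq3$) and $\Sp_{2n}$ ($n\geq2$), Publ. Math. IH\'ES 33 (1967).

\bibitem{BF} T. Brendle and B. Farb, The Birman--Craggs--Johnson homomorphism and abelian cycles in the Torelli group, Math. Ann. 338 (2007).

\bibitem{CEFN} T. Church, J. Ellenberg, B. Farb and R. Nagpal, FI-modules over Noetherian rings, Geom. Topol. 18 (2014).

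\bibitem{ChurchFarb} T. Church and B. Farb, Parametrized Abel--Jacobi maps and abelian cycles in the Torelli group, J. Topol. 5 (2012).

\bibitem{Djament} A. Djament, Sur l'homologie des groupes unitaires \`a coefficients polynomiaux, J. K-Theory 10 (2012).

\bibitem{DV} A. Djament and C. Vespa, Foncteurs faiblement polynomiaux, Int. Math. Res. Not. (2019).

\bibitem{Gaifullin} A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, arXiv:2606.13517.

\bibitem{GRW} S. Galatius and O. Randal-Williams, Monoids of moduli spaces of manifolds, Geom. Topol. 14 (2010).

\bibitem{JohnsonSurvey} D. Johnson, A survey of the Torelli group, Contemp. Math. 20 (1983).

\bibitem{JohnsonAbel} D. Johnson, The structure of the Torelli group III: the abelianization of $\mathcal I$, Topology 24 (1985).

\bibitem{KP} M. Kassabov and A. Putman, Equivariant group presentations and the second homology group of the Torelli group, Math. Ann. 376 (2020).

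\bibitem{KK} M. Krannich and A. Kupers, Some Hermitian K-groups via geometric topology, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{KRW} A. Kupers and O. Randal-Williams, On the cohomology of Torelli groups, Forum Math. Pi 8 (2020), and corrigendum.

\bibitem{MPW} J. Miller, P. Patzt and J. Wilson, Central stability for the homology of congruence subgroups and the second homology of Torelli groups, Adv. Math. 354 (2019).

\bibitem{MP} D. Minahan and A. Putman, The second rational homology of the Torelli group, preprint 2025.

\bibitem{Morita} S. Morita, Casson's invariant for homology $3$-spheres and characteristic classes of surface bundles I, Topology 28 (1989).

\bibitem{Nagpal} R. Nagpal, FI-modules and the cohomology of modular representations of symmetric groups, thesis, University of Wisconsin, 2015.

\bibitem{PW} T. Pirashvili and F. Waldhausen, Mac Lane homology and topological Hochschild homology, J. Pure Appl. Algebra 82 (1992).

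\bibitem{PutmanPartial} A. Putman, Partial Torelli groups and homological stability, Algebr. Geom. Topol. 23 (2023).

\bibitem{PutmanCalc} A. Putman, Calculating the second rational cohomology group of the Torelli group, arXiv:2604.24733.

\bibitem{RW} O. Randal-Williams, `Group-completion', local coefficient systems and perfection, Q. J. Math. 64 (2013).

\bibitem{RWW} O. Randal-Williams and N. Wahl, Homological stability for automorphism groups, Adv. Math. 318 (2017).

\bibitem{Steinberg} R. Steinberg, Representations of algebraic groups, Nagoya Math. J. 22 (1963).

\bibitem{Vladimirov} A. Vladimirov, Torsion in the homology of the Torelli group and the Birman--Craggs--Johnson homomorphism, arXiv:2607.02107.

\end{thebibliography}
\end{document}
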